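# Polynomial bounds for the torsion of elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an elliptic curve over a number field of degree $d$ has $O_\varepsilon(d^{12+\varepsilon})$ rational torsion points. This settles the conjecture that Merel's uniform bound can be taken polynomial in $d$. For curves without complex multiplication we also give polynomial bounds for the size of an isogeny class and, when $d$ is odd, for the degree of a rational cyclic isogeny.

## 1. Introduction

### 1.1. Results

Throughout, $K$ is a number field of degree $d$ and $\varepsilon>0$. Implied constants are effective and depend at most on $\varepsilon$. "Non-CM" means without complex multiplication over $\overline{\mathbb Q}$.

**Theorem 1.** For every elliptic curve $E/K$,
$$\#E(K)_{\rm tors}\ll d^{12+\varepsilon}.$$

We deduce this from a statement about $X_0(N)$: the Fricke involution moves a non-CM point of low degree to within a small isogeny of one of its Galois conjugates.

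**Theorem 2.** There is an effective constant $C_\varepsilon$ with the following property. Let $E/K$ be non-CM, and let $C\subset E$ be a $K$-rational cyclic subgroup of order $N\ge C_\varepsilon d^{12+\varepsilon}$. Then there are $\sigma\in{\rm Gal}(\overline{\mathbb Q}/\mathbb Q)$ and an isogeny $\alpha:E\to(E/C)^\sigma$ over $\overline{\mathbb Q}$ such that
$$\deg\alpha\le 48d,\qquad \alpha(C)\subset (E[N]/C)^\sigma .$$

**Theorem 3.** Let $E/K$ be non-CM.

(a) The curves $\overline{\mathbb Q}$-isogenous to $E$ have only $O(d^{24+\varepsilon})$ distinct $j$-invariants in $K$.

(b) If $E$ has a $K$-rational cyclic subgroup of order $N$, then $N=Mn$ with $M$ squarefree and $n\ll d^{24+\varepsilon}$. If $d$ is odd, then $N\ll d^{24+\varepsilon}$.

### 1.2. Previous work

Merel [Me] bounded $\#E(K)_{\rm tors}$ in terms of $d$. The best published general bounds are exponential. Oesterlé showed that a prime torsion order is at most $(3^{d/2}+1)^2$ (see [DKSS]). Parent [P1] showed that a prime power torsion order is at most $129(5^d-1)(3d)^6$. Yap's recent new proof of Merel's theorem [Y] does not claim better bounds.

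The existence of a polynomial bound is a folklore conjecture, recorded in [CCS, Conjecture 1] and [CP2]. It was known for restricted families:

- integral $j$-invariant, by Hindry–Silverman [HS];
- CM curves, with the sharp order $d\log\log d$, by Clark–Pollack [CP1];
- rational $j$-invariant [CP2], improved to $d^{1+\varepsilon}$ by Bourdon [Bo];
- one geometric isogeny class [Ge], or all classes containing a rational $j$-invariant [BG].

For $d=1$, Theorem 3 is contained in the work of Mazur [Ma] and Kenku [Ke]. For $d>1$, Banwait and Derickx [BD] bounded prime isogeny degrees for certain types of isogeny character. Turcas [T] obtained ineffective uniform bounds from the Bombieri–Lang conjecture.

Turcas also reports [T, §1.4] an announcement by Alpöge of December 2026, released without proofs. It includes Vojta's conjecture, and the statement that the mod $p$ image of a non-CM curve contains ${\rm SL}_2(\mathbb F_p)$ for all primes $p>cd^4$. For prime orders, that statement would be stronger than ours. As reported, it bounds each prime separately, so it does not give a polynomial bound for prime powers or for the product of the primes. Our theorems are unconditional and cover all $N$.

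### 1.3. Method

Padurariu and Saia [PS] control points on Atkin–Lehner quotients of Shimura curves through the dual graphs of the bad fibres. They combine these with the spectral gap, via [Ab], and with the Atkin–Lehner signs on the Jacobian. Similar ingredients appear in our study of heights on $X_0(N)$, with the Katz–Mazur fibres in place of the Čerednik–Drinfeld ones.

The dual graphs and the spectral gap give a form of Mumford's gap inequality [Mu] that is uniform in $N$ (§2). The two signs of the Fricke involution give two linear relations among Hecke translates of a point (§3). If Theorem 2 fails, these combine into a relation with exactly one positive coefficient, which contradicts the gap inequality (§4).

The use of heights on the winding quotient is due to Parent [P2], and the use of isogeny estimates as lower bounds for heights follows Bilu–Parent [BP]. Generating series of height pairings go back to Gross–Zagier [GZ]. Heat kernel bounds for Green functions of modular curves go back to Jorgenson–Kramer [JK].

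### 1.4. Quoted results

Let $h$ be the absolute logarithmic Weil height. We use the following results, and state others where they are needed.

- **Rank zero** ([KL]; [Ka, Cor. 14.3]). If $f$ is a weight 2 newform on some $\Gamma_0(M)$ and $L(f,1)\neq0$, then $A_f(\mathbb Q)$ is finite.
- **Isogeny estimate** [GR, Thm 1.4]. Two $\overline{\mathbb Q}$-isogenous curves $E,E'$ over $K$ are linked by an isogeny of degree at most $10^{13}d^2\max(h_F(E),\log d,1)^2$. Here the stable Faltings height satisfies $h_F(E)\le h(j(E))/12+O(1)$.
- **Heights under isogeny** [Pz, Thm 1.1]. If $E\to E'$ is an isogeny of degree $m$, then
$$|h(j(E))-h(j(E'))|\le 10+12\log m. \tag{1}$$

In estimates, $\varepsilon$ may change by a bounded factor from line to line.

## 2. A gap inequality uniform in the level

Let $N\ge2$ and $X=X_0(N)$. Let $J$ be its Jacobian, $\gamma$ its genus, and $\psi\ge N$ the degree of $j:X\to\mathbb P^1$. By the genus formula, $\gamma/\psi\to1/12$ as $N\to\infty$.

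For $a\in X(\overline{\mathbb Q})$ put $h(a)=h(j(a))$, which is $0$ at cusps. Let $x_a\in J(\overline{\mathbb Q})\otimes\mathbb R$ be the class of $a-\infty$. By Manin–Drinfeld, $x_a=0$ when $a$ is a cusp. Write $\langle\ ,\ \rangle$ for the Néron–Tate pairing, normalized as in (3) below.

**Proposition 4.** There is an absolute constant $C_0$ such that:

(i) for all $a\ne b$,
$$\langle x_a,x_b\rangle\le \frac{h(a)+h(b)+C_0\log N}{\psi};$$

(ii) if $4\mid N$, then for all $a$,
$$\langle x_a,x_a\rangle\ge \frac{2\gamma}{\psi}\,h(a)-C_0\log N .$$

### 2.1. Green functions

Work over a number field $F$ over which all points under discussion are defined. Normalize $|\cdot|_v$ to extend the usual absolute values of $\mathbb Q$, and put $n_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. At finite places we use potential theory on Berkovich curves over $\mathbb C_v$ [Z, Th].

Define a probability measure $\mu^1_v$ on the $j$-line as follows. For finite $v$, it is the Dirac mass at the Gauss point. For infinite $v$, it is a fixed smooth, conjugation-invariant measure supported in the disc $D=\{|j-100|\le1\}$.

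Let $j:Y\to\mathbb P^1$ be a connected cover of degree $n$, and put $\mu=j^*\mu_v^1/n$. Let $g^Y_v$ be the Green function of $\mu$. It is symmetric and is characterized by
$$-dd^c g^Y_v(a,\cdot)=\delta_a-\mu,\qquad \int g^Y_v(a,\cdot)\,d\mu=0.$$
Near the diagonal it has the singularity $-\log|z(a)-z(b)|_v$. We extend it bilinearly to divisors. For a map $\pi:Y\to Y'$ over $\mathbb P^1$, the characterization gives
$$g_v^Y(a,\pi^*b)=g_v^{Y'}(\pi a,b). \tag{2}$$

Write $g_v=g^X_v$ and $I(a,b)=\sum_v n_vg_v(a,b)$. For divisors of degree zero with disjoint supports, Néron's local decomposition of the height is
$$\langle D_1,D_2\rangle=-I(D_1,D_2). \tag{3}$$

**Lemma 5.** For $a\ne b$ in $X(\overline{\mathbb Q})$,
$$\langle x_a,x_b\rangle+I(a,b)=\frac{h(a)+h(b)+O(1)}{\psi}.$$

*Proof.* On $\mathbb P^1$ the Green function is minus the logarithm of the chordal distance, up to a bounded function at the infinite places. So the analogue of $I$ on $\mathbb P^1$ is $I^1(s,t)=h(s)+h(t)+O(1)$.

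Choose distinct $s,t\in\mathbb P^1(\overline{\mathbb Q})$ different from $j(a)$ and $j(b)$. Fibres of $j$ are linearly equivalent to a cuspidal divisor, so $a-j^*s/\psi$ and $b-j^*t/\psi$ represent $x_a$ and $x_b$. By (2) and (3),
$$\langle x_a,x_b\rangle+I(a,b)=\frac{I^1(j(a),t)+I^1(s,j(b))-I^1(s,t)}{\psi}.\qquad\square$$

**Lemma 6.** We have $g_v\ge-\kappa_v/\psi$ everywhere, where $\kappa_v=O(\log N)$ for infinite $v$, $\kappa_v=8\log p$ for $v\mid p\mid 12N$, and $\kappa_v=0$ otherwise. In particular $\sum_vn_v\kappa_v\ll\log N$.

*Proof.* Let $Y=X(12N)$ be the geometrically connected curve of full level $12N$, and let $n$ be its degree over the $j$-line. By (2), each value of $g_v$ is a sum of $n/\psi$ values of $g_v^Y$. So it suffices to show that $g^Y_v\ge-\kappa_v/n$.

The function $g_v^Y(a,\cdot)$ is superharmonic outside the support of $\mu$. By the minimum principle in each variable, we may assume that $a$ and $b$ both lie in that support.

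*Good primes.* If $v$ is finite and $v\nmid 12N$, the support is a single point, and there $g_v^Y=0$.

*Bad primes.* Let $v\mid p\mid 12N$. Write $12N=p^eL$ with $p\nmid L$, so that $L\ge3$. Let $\mathcal O$ be the completed maximal unramified extension of $\mathbb Z_p[\zeta_{p^e}]$. We use the Katz–Mazur model of $Y$ over $\mathcal O$ [KM, Chs. 5, 9, 10 and Thm 13.7.6]. It is regular and finite over the $j$-line. Its special fibre is reduced and has $\nu=p^{e-1}(p+1)$ smooth components $Z_1,\dots,Z_\nu$. Every component passes through each of the
$$s=(p-1)\,\#{\rm SL}_2(\mathbb Z/L)/24$$
supersingular points.

The measure $\mu$ is uniform on the $\nu$ Berkovich points $\xi_i$ attached to the components. Let $\Delta=-(Z_i\cdot Z_k)$ be the Laplacian of the dual graph weighted by intersection numbers. Let $\Delta^+$ be its inverse on vectors of sum zero, extended by zero on constant vectors. The function $g_v^Y(\xi_i,\cdot)$ is the model function of a vertical $\mathbb Q$-divisor, and
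$$g_v^Y(\xi_i,\xi_k)=\frac{\log p}{\varphi(p^e)}\,\Delta^+_{ik}.$$

Let $\Pi$ be the matrix with all entries $1/\nu$. Since $Z_i\cdot Z_k\ge s$ for $i\neq k$, we can write $\Delta=s\nu(1-\Pi)+\Delta'$, where $\Delta'$ is again the Laplacian of a graph with nonnegative weights. Then
$$\Delta^+=(s\nu+\Delta')^{-1}-\Pi/(s\nu).$$
The first matrix has nonnegative entries, by the discrete minimum principle. So $\Delta^+_{ik}\ge-1/(s\nu^2)$. Since $n=\frac12\#{\rm SL}_2(\mathbb Z/L)\,p^{3e-2}(p^2-1)$, we have
$$\varphi(p^e)\,s\nu^2=n\,\frac{p^2-1}{12p}\ge \frac n8,$$
which gives the claim.

*Infinite places.* Let $P_t$ be the heat kernel of the hyperbolic surface $\Gamma(12N)\backslash\mathbb H$, whose area is $V=\pi n/3$. Put
$$\mathcal G(a,b)=2\pi\int_0^\infty\big(P_t(a,b)-1/V\big)\,dt .$$
By Selberg's theorem [Se], the spectrum orthogonal to the constants lies in $[3/16,\infty)$. Hence for $t\ge1$,
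$$|P_t(a,b)-1/V|\le e^{-3(t-1)/16}\sqrt{P_1(a,a)P_1(b,b)} .$$
For $j(a)\in D$ we have $P_1(a,a)\ll1$, because the Poincaré series defining it is part of the corresponding series for ${\rm PSL}_2(\mathbb Z)$. Use $P_t\ge0$ for $t\le1+6\log n$, and the displayed bound for larger $t$. This gives $\mathcal G(a,b)\ge-O(\log N)/n$ for $a,b$ above $D$.

Next,
$$g^Y_v(a,b)=\mathcal G(a,b)-\mathcal G(a,\mu)-\mathcal G(\mu,b)+\mathcal G(\mu,\mu).$$
Indeed, as a function of $b$ the right side has the correct Laplacian away from the cusps and has $\mu$-mean zero. Near each cusp it is harmonic and square-integrable, so it extends harmonically across the cusp.

Finally, summing over the fibres of $j$ gives $\mathcal G(a,\mu)=\mathcal G^1(j(a),\mu^1_v)/n$, where $\mathcal G^1$ is the same function for ${\rm PSL}_2(\mathbb Z)$. So the last three terms are $O(1/n)$ above $D$. $\square$

### 2.2. Proof of Proposition 4

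Part (i) follows from Lemmas 5 and 6.

For (ii), we may assume that $a$ is not a cusp. At each place take a disc about $j=\infty$. For finite $v$, it is $\{|j|_v>1\}$, with the Tate parameter $q$ as coordinate. For infinite $v$, it is the image of $\{{\rm Im}\,\tau>2\}$ together with the cusp, with coordinate $e^{4\pi}q$.

The preimage of this disc in $X$ is a disjoint union of open unit discs, one for each cusp $c$. On the disc of $c$ the map is $z\mapsto z^{r_c}$, where $r_c\le N$ is the width of $c$. At finite places this follows from the Tate curve.

Put $\ell_{c,v}(a)=-\log|z(a)|_v$ if $a$ lies in the disc of $c$, and $\ell_{c,v}(a)=0$ otherwise. Put $\ell_c=\sum_vn_v\ell_{c,v}(a)$. Then
$$\sum_c r_c\ell_c=h(a)+O(1),\qquad \sum_c r_c=\psi. \tag{4}$$

These discs avoid the support of $\mu$. So for two points $z,z'$ of one disc, Lemma 6 and the minimum principle give
$$g_v(z,z')+\frac{\kappa_v}{\psi}\ \ge\ \begin{cases}-\log|z-z'|_v& v\text{ finite},\\[2pt] \log\left|\dfrac{1-z\overline{z'}}{z-z'}\right|& v\text{ infinite}.\end{cases} \tag{5}$$

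Take $z'=0$, sum over $v$, and use Lemma 5 with $x_c=0$. We get $\ell_c\le (h(a)+C_1\log N)/\psi$ with $C_1$ absolute. Write
$$\ell_c=\frac{h(a)+C_1\log N}{\psi}-\epsilon_c,\qquad \epsilon_c\ge0.$$
By (4), $\sum_c r_c\epsilon_c\ll\log N$.

The map $X\to X_0(4)\cong\mathbb P^1$ has degree $\delta=\psi/6$ and is ramified only at cusps. Let $e_c\le r_c$ be its ramification indices. By Riemann–Hurwitz, $\sum_c(e_c-1)=2\gamma-2+2\delta$.

Let $a'$ run over the $\delta-1$ other points in the fibre through $a$. If $a$ has coordinate $z$ in the disc of $c$, these points include $\zeta z$ for all $\zeta\ne1$ with $\zeta^{e_c}=1$. The sum of the right side of (5) over these $\zeta z$ is at least $-(e_c-1)\log|z|_v$ for finite $v$. For infinite $v$ it is at least $-(e_c-1)\log|z|-\log e_c$. Using Lemma 6 for all remaining terms, we obtain
$$\sum_{a'}I(a,a')\ \ge\ \sum_c(e_c-1)\ell_c-O(\log N)\ \ge\ \frac{2\gamma-2+2\delta}{\psi}\,h(a)-O(\log N).$$

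The fibre is linearly equivalent to a cuspidal divisor, so $x_a=-\sum_{a'}x_{a'}$. Also $h(a')=h(a)$. Lemma 5 now gives
$$\langle x_a,x_a\rangle=\sum_{a'}I(a,a')-(\delta-1)\frac{2h(a)+O(1)}{\psi}\ \ge\ \frac{2\gamma}{\psi}h(a)-O(\log N).\qquad\square$$

## 3. Two relations in the Jacobian

### 3.1. Hecke correspondences

Let $\mathcal S$ be the set of non-cuspidal, non-CM points $a=(E_a,C_a)$ of $X(\overline{\mathbb Q})$. The Fricke involution is $wa=(E_a/C_a,\,E_a[N]/C_a)$.

A *morphism* $a\to b$ is an isogeny $\alpha:E_a\to E_b$ with $\alpha(C_a)\subset C_b$. If morphisms exist, they are the nonzero multiples of a single one. Let $m(a,b)$ be its degree, and put $m(a,b)=\infty$ if there is no morphism.

The dual of a morphism is a morphism, because $C_a$ is its own orthogonal complement for the Weil pairing. So $m$ is symmetric. It also has the following properties:

- $m(a,b)=1$ only if $a=b$;
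- $m(wa,wb)=m(a,b)$ and $m(a,wa)=N$;
- $m(a,c)\le m(a,b)\,m(b,c)$.

Let $R$ be the ring of integer $2\times2$ matrices whose lower left entry is divisible by $N$. Define a correspondence $R_n$ on $X$ by
$$R_n(\tau)=\sum_{\beta\in\Gamma_0(N)\backslash\{\beta\in R\,:\,\det\beta=n\}}\beta\tau .$$
It equals $T_n$ when $\gcd(n,N)=1$.

The cosets correspond to isomorphism classes of pairs consisting of a point $a$ and a morphism of degree $n$ from $a$ to the given point. So $R_n$ is defined over $\mathbb Q$ and commutes with $w$. It sends cusps to cusps, and for $c\in\mathcal S$ we have
$$R_nx_c=\sum_{\substack{a\in\mathcal S,\ k\ge1\\ k^2m(c,a)=n}}x_a. \tag{6}$$

**Lemma 7.** The number of terms in (6) is $O(n^{1+\varepsilon})$, uniformly in $N$.

*Proof.* The number of cosets is a product of local counts over $p^r\,\|\,n$. Give $R\otimes\mathbb Z_p$ additive measure $1$. Its unit group has measure at least $1/4$, so each coset has measure at least $p^{-2r}/4$.

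With the off-diagonal entries fixed, the condition $p^r\mid\det$ has the form $xy\equiv z\pmod{p^r}$ in the diagonal entries $x,y$. Splitting according to $\min(v_p(x),r)$ shows that its solutions have measure at most $(r+1)p^{-r}$. So the local count is at most $4(r+1)p^r$. $\square$

### 3.2. The functional equation

Put $T=\sqrt N/(2\pi)$.

**Lemma 8.** In ${\rm End}(J)\otimes\mathbb R$:

(i) $(1+w)\sum_{n\ge1} e^{-n/T}R_n=0$;

(ii) $(1-w)\sum_{n\ge1} n^{-1}e^{-n/T}R_n$ annihilates $J(\mathbb Q)\otimes\mathbb R$.

*Proof.* The algebra ${\rm End}(J)\otimes\mathbb R$ acts faithfully on $S_2(\Gamma_0(N))$. Fix a newform $f$ of level $N_f\mid N$, with local components $\pi_p$. Consider the operator
$$Z(s)=\sum_nR_nn^{-s}$$
on the span of $f$ and its old forms. It is the tensor product of the local integrals
$$Z_p(s)=\int_{{\rm GL}_2(\mathbb Q_p)}\Phi_p(\beta)\,\pi_p(\beta)\,|\det\beta|_p^s\,d^\times\beta .$$
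Here $\Phi_p$ is the indicator function of $R\otimes\mathbb Z_p$, and $(R\otimes\mathbb Z_p)^\times$ has volume $1$.

We use the local theory of Godement–Jacquet [GJ, Thm 3.3], in the normalization with centre $s=1$. It says that $Z_p(s)/L_p(f,s)$ is a polynomial in $p^{\pm s}$. This polynomial is $1$ for $p\nmid N$. It also says that
$$\frac{\int\widehat\Phi_p(\beta)\,\pi_p(\beta^{-1})\,|\det\beta|_p^{2-s}\,d^\times\beta}{L_p(f,2-s)}=\epsilon_p\,p^{v_p(N_f)(1-s)}\,\frac{Z_p(s)}{L_p(f,s)}, \tag{7}$$
where $\epsilon_p$ is the local root number and the Fourier transform is taken for the trace form.

The dual lattice of $R$ is $W^{-1}R$, where $W=\left(\begin{smallmatrix}0&1\\-N&0\end{smallmatrix}\right)$. So $\widehat\Phi_p$ is $p^{-v_p(N)}$ times the indicator function of $W^{-1}R\otimes\mathbb Z_p$. The ring $R$ is stable under the adjugate map, and $\pi_p$ has trivial central character. Hence the numerator on the left of (7) equals
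$$p^{v_p(N)(1-s)}Z_p(2-s)\,\pi_p(W).$$

Multiply (7) over all $p$, and use the functional equation of $L(f,s)$, whose sign is $-\prod_p\epsilon_p$. We find that $\Xi(s)=T^s\Gamma(s)Z(s)$ satisfies
$$\Xi(s)=-w\,\Xi(2-s).$$
Since $Z(s)$ is $L(f,s)$ times a polynomial in finitely many $p^{\pm s}$, the function $\Xi$ is entire and decays rapidly in vertical strips. For the same reason, $Z(1)=0$ if $L(f,1)=0$.

Now $\Xi$ is the Mellin transform of $\Theta(y)=\sum_n e^{-ny/T}R_n$. Mellin inversion gives $\Theta(1/y)=-y^2w\,\Theta(y)$. Setting $y=1$ proves (i).

Splitting the integral $\Xi(1)=\int_0^\infty\Theta(y)\,dy$ at $y=1$ shows that the operator in (ii) is $Z(1)$. It preserves each $A_f$-isotypic factor of $J$. If $A_f(\mathbb Q)$ is infinite, the rank zero theorem shows that $L(f',1)=0$ for every conjugate $f'$ of $f$. The operator then vanishes on that factor. The other factors contribute nothing to $J(\mathbb Q)\otimes\mathbb R$. $\square$

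### 3.3. The relations as functions on points

For $m\ge1$ put
$$\theta(m)=\frac{\sum_{k\ge1}e^{-k^2m/T}}{\sum_{k\ge1}e^{-k^2/T}},\qquad \lambda(m)=\sum_{k\ge1}\frac{e^{-k^2m/T}}{k^2m},$$
and put $\theta(\infty)=\lambda(\infty)=0$. Note that $\theta(1)=1$. For large $N$ we have, uniformly in $m$,
$$\theta(m)\le \frac{1.01}{\sqrt m},\qquad \lambda(m)=\frac{\zeta(2)}m+O(N^{-1/4}),\qquad \lambda(m)\ll \frac{\theta(m)}{\sqrt m}. \tag{8}$$

The first estimate holds because $\sum_{k\ge1}e^{-k^2x}$ lies between $\frac12\sqrt{\pi/x}-1$ and $\frac12\sqrt{\pi/x}$. The second follows from $(1-e^{-n/T})/n\le\min(1/T,1/k^2)$ for $n=k^2m$. The third follows from $\sum_{k\ge1}e^{-k^2x}\gg e^{-x}x^{-1/2}$ and $\lambda(m)\le\zeta(2)e^{-m/T}/m$.

Call a function $f:\mathcal S\to\mathbb R$ a *relation* if
$$\sum_{a\in\mathcal S} f(a)\langle x_a,x_b\rangle=0\quad\text{for all }b\in\mathcal S,$$
with absolute convergence. Relations form a vector space.

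By (6) and Lemma 8(i), for every $c\in\mathcal S$ the function
$$\vartheta_c(a)=\theta(m(c,a))+\theta(m(wc,a))$$
is a relation. By (6) and Lemma 8(ii), for every Galois orbit $\Omega\subset\mathcal S$ the function
$$u_\Omega(a)=\sum_{c\in\Omega}\big(\lambda(m(c,a))-\lambda(m(wc,a))\big)$$
is a relation. Convergence follows from the exponential decay of the weights, Lemma 7 and (1), since for fixed $N$ the height of $x_a$ is at most linear in $1+h(a)$.

We have $u_\Omega(wa)=-u_\Omega(a)$. For large $N$ we also have
$$\vartheta_c(c)\ge1,\qquad 0\le\vartheta_c(a)\le\tfrac34\quad\text{for }a\notin\{c,wc\}. \tag{9}$$
Indeed, for such $a$ the numbers $m(c,a)$ and $m(wc,a)$ are both at least $2$, and their product is at least $N$. So $\vartheta_c(a)\le1.01(2^{-1/2}+N^{-1/4})$.

## 4. Proof of Theorem 2

**Proposition 9.** Let $4\mid N$. Let $P\in\mathcal S$ be given by a pair $(E,C)$ defined over a field of degree at most $d$, and let $\Omega$ be its Galois orbit. If $m(P,wc)>2d$ for all $c\in\Omega$, then $N\ll d^{12+\varepsilon}$.

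*Proof.* We may assume that $N$ is large and that $d\le N^{1/12}$. Put $H=h(P)$. The least degree of an isogeny $E\to E/C$ is $N$, so the isogeny estimate gives $H\gg N^{5/12}$. In particular $\log N=o(H)$.

*Step 1: a relation that is positive at few points.* Put
$$\rho=\frac1{8\sqrt d},\qquad f_0=u_\Omega-\rho\sum_{c\in\Omega}\vartheta_c,\qquad A=\{a\in\mathcal S:f_0(a)>0\}.$$
Let $U=\sum_{c\in\Omega}1/m(c,P)$, so that $U\ge1$. By (8) and the hypothesis,
$$u_\Omega(P)\ge\zeta(2)\left(U-\tfrac12\right)-O(dN^{-1/4})\ge U/2 .$$
By (8) and Cauchy–Schwarz,
$$\sum_{c\in\Omega}\vartheta_c(P)\le1.01\big(\sqrt{dU}+\sqrt{d/2}\big)\le2\sqrt d\,U .$$
Hence $f_0(P)\ge1/4$, and $P\in A$.

If $a\in A$, then $\lambda(m(c,a))>\rho\,\theta(m(c,a))$ for some $c\in\Omega$. By (8) this forces $m(c,a)\ll d$. So Lemma 7 gives
$$\#A\ll d^{3+\varepsilon}.$$
By (1), every point of $\Omega\cup w\Omega\cup A\cup wA$ has height $H+O(\log N)$. Also $u_\Omega>0$ on $A$, and $u_\Omega$ changes sign under $w$. Therefore $A\cap wA=\emptyset$.

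*Step 2: a relation that is positive at one point.* Put $S=\sum_{c\in A}\vartheta_c$. By (9), $S\ge1$ on $A$.

To bound $S(a)$ from above, use $\theta(m)\ll m^{-1/2}$ and split the terms at $m=(\#A)^{1/2}$. With Lemma 7 this gives
$$S(a)\ll\sum_{m\le(\#A)^{1/2}}m^{1/2+\varepsilon}+(\#A)^{3/4}\ll d^{9/4+\varepsilon}.$$

Let
$$t=\max_{a\in A}\frac{f_0(a)}{S(a)-3/4},$$
and let $b\in A$ attain the maximum. Taking $a=P$ shows that
$$t\gg d^{-9/4-\varepsilon}. \tag{10}$$

Consider the relation
$$f=f_0-t\sum_{c\in A\setminus\{b\}}\vartheta_c=f_0-tS+t\vartheta_b.$$
Outside $A$ we have $f\le f_0\le0$. On $A$, the definition of $t$ gives $f(a)\le t(\vartheta_b(a)-3/4)$, with equality at $a=b$. Since $wb\notin A$, (9) gives
$$f(b)\ge t/4,\qquad f(a)\le0\quad\text{for all }a\ne b .$$

*Step 3: the gap inequality.* Put $\eta(a)=(h(a)+h(b)+C_0\log N)/N$. Because $f$ is a relation, Proposition 4 gives
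$$tH\ll f(b)\langle x_b,x_b\rangle=\sum_{a\ne b}|f(a)|\,\langle x_a,x_b\rangle\le\sum_a|f(a)|\,\eta(a). \tag{11}$$

Let $c\in\Omega\cup w\Omega\cup A\cup wA$. By (1), $\eta(a)\ll H\,m(c,a)^\varepsilon/N$ whenever $m(c,a)$ is finite. Expand $\theta$ and $\lambda$, and group the terms by $n=k^2m(c,a)$. Lemma 7 gives
$$\sum_a\theta(m(c,a))\,\eta(a)\ll\frac{H}{N\sqrt T}\sum_nn^{1+\varepsilon}e^{-n/T}\ll HN^{-1/4+\varepsilon},$$
$$\sum_a\lambda(m(c,a))\,\eta(a)\ll\frac HN\sum_nn^{\varepsilon}e^{-n/T}\ll HN^{-1/2+\varepsilon}.$$

Insert these bounds in (11) and cancel $H$:
$$t\ll N^\varepsilon\big(dN^{-1/2}+d^{1/2}N^{-1/4}+t\,d^3N^{-1/4}\big).$$
Divide by $t$, and use (10) and $d\le N^{1/12}$:
$$1\ll N^\varepsilon\big(d^{13/4}N^{-1/2}+d^{11/4}N^{-1/4}+d^3N^{-1/4}\big)\ll d^3N^{-1/4+\varepsilon}.$$
Thus $N\ll d^{12+\varepsilon}$. $\square$

*Proof of Theorem 2.* Choose a cyclic subgroup $\widetilde C\supset C$ of order $4N$. There are at most six choices, so $\widetilde C$ is defined over a field of degree at most $6d$.

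If $C_\varepsilon$ is large enough, Proposition 9 at level $4N$ gives some $\sigma$ and a morphism
$$(E,\widetilde C)\to \big(w(E,\widetilde C)\big)^\sigma$$
of degree at most $12d$.

The marked subgroup of $w(E,\widetilde C)$ is the kernel of the dual isogeny $E/\widetilde C\to E$. This dual factors as $E/\widetilde C\to E/C\to E$. The first map has degree $4$, and the second has kernel $E[N]/C$. Composing our morphism with the $\sigma$-conjugate of the first map gives the required $\alpha$. $\square$

## 5. Proofs of Theorems 1 and 3

Put $B=C_\varepsilon d^{12+\varepsilon}$. We may assume that $B>48d$. Write $G_K={\rm Gal}(\overline{\mathbb Q}/K)$.

### Proof of Theorem 1

For CM curves, [CP1] gives the stronger bound $O(d\log\log 3d)$. So let $E$ be non-CM.

Write $E(K)_{\rm tors}=C_1\oplus C_2$ with $C_i$ cyclic of order $n_i$ and $n_1\mid n_2$. Put $N=n_1n_2$. If $N<B$ there is nothing to prove, so suppose that $N\ge B$.

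Consider the composite $E/C_1\to E\to E/C_2$, in which the first map is dual to the quotient map. Since $C_1\cap C_2=0$, it is a cyclic $K$-isogeny of degree $N$. Its kernel $C$ maps onto $C_2$. So the character $\chi:G_K\to(\mathbb Z/N)^\times$ giving the action on $C$ satisfies $\chi\equiv1\pmod{n_2}$.

By the Weil pairing, $G_K$ acts on the kernel $C'$ of the dual isogeny through $\omega\chi^{-1}$, where $\omega$ is the cyclotomic character.

Theorem 2 gives an isogeny $\alpha:E/C_1\to(E/C_2)^\sigma$ of degree at most $48d$ with $\alpha(C)\subset(C')^\sigma$. The group of homomorphisms between these curves is infinite cyclic. So $\alpha$ is defined over an extension $F$ of $K\cdot\sigma K$ of degree at most $2$, and $[F:\mathbb Q]\le2d^2$.

The group $\alpha(C)$ is cyclic of order $N/r$ for some $r\le48d$. It is a quotient of $C$ and a subgroup of $(C')^\sigma$. Hence on $G_F$ we have
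$$\chi\equiv\omega\,(\chi^\sigma)^{-1}\pmod{N/r},$$
where $\chi^\sigma$ is the character of $C^\sigma$. Both $\chi$ and $\chi^\sigma$ are trivial modulo $n_2$. So $\omega$ is trivial on $G_F$ modulo
$$n'=\gcd(n_2,N/r)\ge n_2/r.$$

Thus $F$ contains the $n'$-th roots of unity, and $\varphi(n')\le2d^2$. It follows that $n_2\ll d^{3+\varepsilon}$ and $N\le n_2^2\ll d^{6+\varepsilon}$. In all cases $N\ll d^{12+\varepsilon}$. $\square$

### Proof of Theorem 3

Let $\mathcal I$ be the set of $\overline{\mathbb Q}$-isomorphism classes of curves isogenous to $E$. For $E_1,E_2\in\mathcal I$, let $\partial(E_1,E_2)$ be the least degree of an isogeny between them.

Suppose that $E_1$ and $E_2$ have $j$-invariants in $K$, and choose models over $K$. The minimal isogeny is unique up to sign, so its kernel is cyclic and $G_K$-stable. Theorem 2 therefore gives
$$\partial(E_1,E_2)<B,\quad\text{or}\quad \partial(E_1^\sigma,E_2)\le48d\ \text{ for some }\sigma\text{ with }E_1^\sigma\in\mathcal I. \tag{12}$$

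(a) Apply (12) with $E_1=E$. The curve $E$ has at most $d$ conjugates, and each curve has $O(x^2)$ cyclic subgroups of order at most $x$. So there are $O(B^2+d^3)$ possibilities for $E_2$.

(b) We use Elkies' tree argument [El]. The set $\mathcal I$ is the restricted product, over all primes $\ell$, of the vertex sets of the $\ell$-isogeny trees. The distance in the $\ell$-th tree is $v_\ell(\partial)$.

The group $G=\{\sigma:E^\sigma\in\mathcal I\}$ contains $G_K$ with index dividing $d$. It acts on each tree with a finite orbit, so it fixes a vertex or stabilizes an edge. For almost all $\ell$ it fixes the vertex of $E$.

If $G$ fixes a vertex of the $\ell$-th tree, let $\mathcal C_\ell$ consist of one such vertex, chosen to be that of $E$ when possible. Otherwise let $\mathcal C_\ell$ consist of the two ends of a stable edge. Then $\mathcal C=\prod_\ell\mathcal C_\ell$ is a finite $G$-stable subset of $\mathcal I$, and $\partial$ takes squarefree values on $\mathcal C\times\mathcal C$.

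The group $G_K$ fixes the vertex of $E$, so it cannot exchange the ends of an edge. Hence every member of $\mathcal C$ has $j$-invariant in $K$. If some $\mathcal C_\ell$ has two elements, then $G_K$ lies in a subgroup of index $2$ in $G$, and $d$ is even. So for odd $d$ the set $\mathcal C$ is a single curve.

Let $E_2$ be $E$ or $E/C$, where $C$ is the given subgroup of order $N$. Choose $E_1\in\mathcal C$ to minimize $\partial(E_1,E_2)$. Since $\mathcal C$ is $G$-stable and $48d<B$, either alternative in (12) gives $\partial(E_1,E_2)<B$.

Passing through $\mathcal C$, we obtain an isogeny $E\to E/C$ of degree $M'n'$, where $n'<B^2$ and $M'$ is squarefree. If $d$ is odd, then $M'=1$. The minimal degree $N$ divides $M'n'$. Take $M=\gcd(N,M')$. Then $N/M$ divides $n'$, so $N/M\ll d^{24+\varepsilon}$. $\square$

**Remark.** We do not expect the exponent $12$ to be optimal. The method does not bound the squarefree factor $M$ in even degree, because the relation $u_\Omega$ vanishes identically when $w\Omega=\Omega$.
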